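\documentclass{article}
\usepackage{amsmath,amssymb}

\title{\LARGE \textbf{On Chords of a Longest Cycle $C$\\ via Spreadings into $G-C$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every longest cycle of a 2-connected graph with minimum degree $\delta\geq10^{50}$ is shown to have a chord, and in fact more than $\delta-10^{50}$ chords at one vertex. Thus the chord conjectures of Thomassen (1976) and Harvey (2017) hold as soon as $\delta$ exceeds an absolute constant. The minimum degree previously required was of order $\sqrt{n}$, where $n$ is the number of vertices.
\end{abstract}

\section{Introduction}

All graphs are finite and simple, and we follow [3] for standard notions. The minimum degree of a graph $G$ is denoted by $\delta$, its order by $n$, and the length of a cycle $C$ by $|C|$. A chord of $C$ is an edge outside $E(C)$ with both ends on $C$.

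In 1976, Thomassen conjectured that every longest cycle of a 3-connected graph has a chord (see [1]). Harvey [9] conjectured the same for 2-connected graphs with $\delta\geq3$. Thomassen's conjecture is known for cubic graphs [13, 14], for planar graphs with $\delta\geq4$ [16], for graphs without a $K_{3,3}$-minor [2] and for graphs of large circumference [15]. Thomassen [14] also showed that in a 3-connected graph with $\delta\geq4$, \emph{some} longest cycle has a chord.

As for degree conditions, Harvey [9] proved that every longest cycle has a chord when $\delta$ is at least a constant times $\sqrt n$. In this paper we replace this bound, for 2-connected graphs, by an absolute constant.\\

\noindent\textbf{Theorem 1}. Every longest cycle of a 2-connected graph with $\delta\geq10^{50}$ has a chord.\\

\noindent\textbf{Theorem 2}. Let $G$ be a 2-connected graph with $\delta\geq10^{50}$, let $e\in E(G)$, and let $C$ be longest among the cycles through $e$. Then some vertex of $C$ is incident with more than $\delta-10^{50}$ chords of $C$.\\

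Harvey's example [9], a $t$-cycle with a copy of $K_t$ attached at each vertex, shows that 2-connectivity cannot be omitted. We have not tried to optimize the constant, and we do not settle the two conjectures for smaller minimum degrees.

Our construction resembles that of Nikoghosyan [11]. He grows disjoint paths, called a spreading, from the vertices of a longest path or cycle, and compares its segments with the detours around them. His bounds express a trade-off: under a degree condition, $G-C$ has either long paths or many attachments to $C$. We use his term and this trade-off, though not his inequalities. Here the spreading consists of trees growing from selected vertices of $C$.

A parity theorem of Cameron and Thomassen [4], which extends Thomason's lollipop argument [12], finds a second cycle in the union of $C$ and the spreading. The use of a parity argument together with an independent transversal comes from Thomassen's work on chords [13, 14]. The main difficulty is that the second cycle may be exactly as long as $C$. A recent example of Du and Zhan [5], for paths in graphs with vertices of degree two, shows that this obstacle is real. We rule out equality by counting over all subgraphs of the union at once and by arranging the trees in a suitable order.

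\section{Terminology}

Given a cycle $C$ of $G$, put $S=V(C)$ and $T=V(G)-S$. The two neighbors of $v\in S$ along $C$ are its $C$-\emph{neighbors} $v^-$ and $v^+$. Distances between vertices of $S$ are measured along $C$. A \emph{segment} is a nonempty proper subset of $S$ consisting of consecutive vertices. Its \emph{boundary vertices} are the vertices just before and just after it. A \emph{detour} is a path with both ends in $S$ and with a nonempty interior contained in $T$.

In a rooted tree, $y$ is an \emph{ancestor} of $z$, and $z$ is a \emph{descendant} of $y$, if $y\neq z$ and $y$ lies on the path from $z$ to the root.

\section{Special definitions}

In this section a cycle $C$ and a set $N\subseteq S$ are fixed. The vertices of $N$ are called \emph{narrow}. A narrow vertex is \emph{lone} if it has no narrow $C$-neighbor.\\

\noindent\textbf{Definition 1} $\{$spreading; root; $\Upsilon(a)$; free path$\}$. A \emph{spreading} consists of a forest $\Upsilon\subseteq G$ and a proper subset $A$ of $S$, whose elements are called \emph{roots}. The forest contains $S$ and has no edge with both ends in $S$. Each of its components either contains exactly one root $a$, and is then denoted by $\Upsilon(a)$, or is a detour with both ends in $N-A$, and is then called a \emph{free path}.\\

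\noindent\textbf{Definition 2} $\{$exposed root; flank$\}$. A root $a$ is \emph{exposed} if $a^-,a^+\notin N\cup A$. In this case $a^-$ and $a^+$ are the \emph{flanks} of $a$. A vertex may be a flank of two exposed roots.\\

\noindent\textbf{Definition 3} $\{$regular spreading$\}$. A spreading is \emph{regular} if its exposed roots can be linearly ordered so that the following hold.
\begin{itemize}
\item[\textbf{(r1)}] Every detour in $\Upsilon$ with a narrow end has at least 14 interior vertices.
\item[\textbf{(r2)}] Every segment contained in $A$, other than a single exposed root, has at most 7 vertices and has a narrow boundary vertex.
\item[\textbf{(r3)}] If $a$ is exposed, then no vertex of $T$ in $\Upsilon(a)$ is adjacent in $\Upsilon$ to two vertices each of which is a flank of a root $\leq a$.
\item[\textbf{(r4)}] If a flank of $a$ is an ancestor of a flank of $a'$, then $a<a'$.
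\end{itemize}

\section{Preliminaries}

Besides the theorems of Hall and Menger, we use four known results.\\

\noindent\textbf{Theorem A} (Cameron and Thomassen [4]). If a graph has a vertex of odd degree, then each edge lies in an even number of cycles that contain all vertices of odd degree.\\

\noindent\textbf{Theorem B} (Haxell [10]). In a graph of maximum degree at most $d$, where $d\geq1$, any family of disjoint vertex sets, each of size at least $2d$, has an independent transversal.\\

\noindent\textbf{Theorem C} (Edmonds [6]). Two matroids on a set $Z$, with rank functions $r$ and $r'$, have a common independent set of size $\min_{U\subseteq Z}(r(U)+r'(Z-U))$.\\

\noindent\textbf{Theorem D} (the local lemma [7], in a standard asymmetric form). Consider finitely many events, each determined by some of a set of independent random variables. Suppose that for each event, the probabilities of the events sharing a variable with it, itself included, have sum at most $1/4$. Then with positive probability none of the events occurs.\\

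The first two lemmas reduce the problem to finding a regular spreading.\\

\noindent\textbf{Lemma 1}. Let $(\Upsilon,A)$ be a spreading, let $B=S-A$ and let $e\in E(C)$. Then $C\cup\Upsilon$ has a cycle $Q\neq C$, containing $e$ and $B$, such that $R_Q=(C\cup\Upsilon)-E(Q)$ is a forest with at most one vertex of $V(Q)-B$ in each component.\\

\noindent\textbf{Lemma 2}. If $C$ has a regular spreading, then every edge of $C$ lies in a cycle longer than $C$.\\

The remaining lemmas serve to construct one.\\

\noindent\textbf{Lemma 3}. Let $C$ be a cycle in a 2-connected graph $G$ with $\delta\geq91k+28$, where $k$ is a positive integer. Call a component of $G-C$ \emph{small} if it has fewer than $k$ neighbors in $S$. Suppose that each vertex of a set $N\subseteq S$ has more than $90k^2$ neighbors in small components. Then there is a forest $F\subseteq G$ containing $N$, each edge of which meets a small component, such that
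\begin{itemize}
\item[(i)] every detour in $F$ has at least 14 interior vertices;
\item[(ii)] every component of $F$ has at most one vertex in $S-N$, and either is a detour or has at least three vertices in $S$.
\end{itemize}

\noindent\textbf{Lemma 4}. Let $N\subseteq S$, and assume that $|C|\geq9$ if there is a lone vertex. Let $M$ be a maximal matching of $C[N]$, and let $\mathcal X$ be a family of disjoint subsets of $N$, each of size at least three. Then $\mathcal X$ can be partitioned into subfamilies, called \emph{chains}, each having two disjoint transversals, called its \emph{states}, such that
\begin{itemize}
\item[(i)] for any choice of one state from each chain, no edge of $M$ has both ends in the union of the chosen states;
\item[(ii)] each state has at most one lone vertex, and if both states of a chain have one, then these two vertices are not at distance two.
\end{itemize}

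\noindent\textbf{Lemma 5}. Let $X_y$ $(y\in Y)$ be nonempty subsets of a finite set $\mathcal H$, and let the finite set $Y$ be partitioned into blocks of size at most four. Then there are sets $\Sigma\subseteq Z\subseteq Y$ such that
\begin{itemize}
\item[(i)] $\Sigma$ has at most one element in each block;
\item[(ii)] for $y\in Z$, the set $X_y$ lies in one component of the hypergraph on $\mathcal H$ with edges $X_\sigma$ $(\sigma\in\Sigma)$;
\item[(iii)] the sets $X_y$ $(y\in Y-Z)$ have representatives with no element used more than four times.
\end{itemize}

\section{Proofs}

\textbf{Proof of Lemma 1}. Count the pairs $(J,Q)$ in which $J$ is a spanning subgraph of $C\cup\Upsilon$ with odd degree at every vertex of $B$, and $Q$ is a cycle of $J$ containing $e$ and all vertices of odd degree in $J$. Since $B\neq\emptyset$, the number of pairs is even by Theorem A.

Fix a cycle $Q$ of $C\cup\Upsilon$ containing $e$ and $B$. The pairs $(J,Q)$ correspond to the sets $E'\subseteq E(R_Q)$ that have odd degree at each vertex of $B$ and even degree at each vertex outside $Q$. There is no condition at the vertices of $V(Q)-B$.

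For $Q=C$ we have $R_Q=\Upsilon$, and there is exactly one such set. Indeed, in a rooted tree the parities at the vertices other than the root determine the edges uniquely, starting from the leaves, and a free path must be taken whole. Hence the number of sets $E'$ is also odd for some $Q\neq C$. If $R_Q$ contained a cycle, or a path joining two vertices of $V(Q)-B$, then symmetric difference with its edge set would pair off the sets $E'$. So $R_Q$ contains neither. \quad $\Delta$\\

\noindent\textbf{Proof of Lemma 2}. Let $e\in E(C)$, take $Q$ from Lemma 1, and suppose that $|Q|\leq|C|$. The cycle $Q$ consists of edges of $C$ and detours in $\Upsilon$. Give each end of each of these detours a weight equal to half the number of interior vertices of the detour. Call the maximal segments missed by $Q$ \emph{gaps}. Then
$$
|Q|-|C|=(\mbox{total weight})-\sum_{I\ \mathrm{a\ gap}}|I|. \eqno(1)
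$$

At each vertex of $S\cap V(Q)$, the number of detour ends equals the number of incident edges of $E(C)-E(Q)$. Fix a bijection between them. Assign to each gap the two detour ends that correspond to the edges joining it to its boundary vertices. No end is assigned twice. A single exposed root receives weight at least 1. Any other gap $I$ receives at least $7+\frac12>|I|$, by (r1) and (r2).

By (1), it follows that $|Q|=|C|$, that every gap is a single exposed root, that every detour end is assigned, and that every detour of $Q$ has exactly one interior vertex. Call a flank of a missed root \emph{moved}. Thus the ends of the detours of $Q$ are exactly the moved vertices, and each edge of $E(C)-E(Q)$ joins a missed root to a moved vertex. Since $Q\neq C$, some root is missed.

Let $p$ be the number of free paths. The forests $R_Q$ and $\Upsilon$ have the same vertices and equally many edges, so $R_Q$ has $|A|+p$ components. Also $|V(Q)-B|=|A|$. By Lemma 1,
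$$
\mbox{exactly $p$ components of $R_Q$ are disjoint from $V(Q)-B$.} \eqno(2)
$$
Narrow vertices are not moved, so the free paths are $p$ such components. We shall find one more.

Let $a$ be the largest missed root. By (r3), $\Upsilon(a)$ contains no detour of $Q$, and hence no moved vertex. Let $y\in\{a^-,a^+\}$. By (r4), no descendant of $y$ is moved. The interior vertex of a detour of $Q$ has a moved child, so it is not a descendant of $y$ either. Therefore exactly one detour of $Q$ ends at $y$, and it passes through the parent of $y$. In particular, $ya$ is the only edge of $E(C)-E(Q)$ at $y$.

Let $U$ consist of $V(\Upsilon(a))$, the vertices $a^-,a^+$ and their descendants. By the preceding paragraph, no edge of $R_Q$ leaves $U$, and $U$ is disjoint from $V(Q)-B$. Since $U$ is also disjoint from the free paths, this contradicts (2). \quad $\Delta$\\

\noindent\textbf{Proof of Lemma 3}. By Hall's theorem, the vertices $v\in N$ adjacent to at least $k$ small components can be assigned distinct adjacent small components $H(v)$. Every other $v\in N$ has more than $90k$ neighbors in one small component $H(v)$.

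Start with $F$ empty and process the vertices of $N$, those of the first kind first. Skip $v$ if it is already in $F$. Otherwise we add a path from $v$ to a vertex of $S-v$ or of $F\cap H(v)$, with interior in $H(v)-F$. Such a step either starts a new component, which is a detour, or attaches a pendant path to an old one. So $F$ remains a forest satisfying (ii). It remains to choose the path so that (i) is preserved.

Put $H=H(v)$. Call a vertex of $F\cap H$ \emph{near} if it is joined to $S$ by a path in $F$ of length at most 14. Fewer than $k$ of the paths added so far meet $H$. On each of them, mark its two ends and the vertices at which later paths were attached. This makes fewer than $3k$ marks. Each near vertex lies within 14 steps of a mark along one of these paths, so there are fewer than $29\cdot3k<90k$ near vertices. If $v$ is of the first kind, there are none. In both cases $v$ has a neighbor $t\in H$ that is not near.

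If $t\in F$, add the edge $vt$. Otherwise let $H'$ be the component of $H-F$ containing $t$. If $H'$ has a neighbor in $F\cap H$ that is not near, add a path from $v$ through $H'$ to this neighbor. Both choices preserve (i).

In the remaining case $H'$ has at most $91k$ neighbors outside itself. Its minimum degree is therefore at least 28, and it contains a cycle $C'$ of length at least 29. By Menger's theorem there are two disjoint paths from $C'$ to $G-H'$, each meeting $C'$ and $G-H'$ only in its ends. We may assume that one of them ends at $v$. Indeed, if neither does, follow a path from $v$ through $H'$ until it first meets $C'$ or one of the two paths, and reroute one path accordingly. Together with the longer arc of $C'$, the two paths form a path from $v$ with at least 14 interior vertices, all in $H'$. Add this path. \quad $\Delta$\\

\noindent\textbf{Proof of Lemma 4}. Choose two \emph{ports} in each $X\in\mathcal X$, with as few of them lone as possible. Join the two ports of each $X$ by a red edge, and color blue the edges of $M$ with both ends ports. Each component of the resulting multigraph is an alternating even cycle, possibly of length two, or an alternating path that begins and ends with a red edge. Take the sets $X$ meeting one component as a chain, and the two classes of the bipartition of this component as its states. This gives (i).

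A lone port has no blue edge, so it is an end of a path, and the two ends of a path lie in different states. Replacing a lone port by another lone vertex of the same set $X$ does not affect this structure. Suppose that both ends of a path are lone. If they lie in the same set $X$, then all vertices of $X$ are lone. If they lie in different sets, then each of these sets has at least two lone vertices. For $|C|\geq9$, the graph joining the pairs at distance two contains no triangle and no 4-cycle. So in both cases the two ends can be chosen as required in (ii). \quad $\Delta$\\

\noindent\textbf{Proof of Lemma 5}. We use a linear substitute for the hypergraphic matroid (compare [8]). For $y\in Y$, let $x_y\in\mathbb R^{\mathcal H}$ be zero outside $X_y$, equal to $1-|X_y|$ at one element of $X_y$, and equal to 1 at the others. Its coordinates sum to zero over $X_y$, but over no nonempty proper subset of $X_y$. Let $r(U)$ be the rank of $\{x_y\mid y\in U\}$, and choose $Z\subseteq Y$ maximizing $|Z|-4r(Z)$.

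For $U\subseteq Y-Z$ we have
$$
|U|\leq4\big(r(Z\cup U)-r(Z)\big)\leq4r(U)\leq4\Big|\bigcup_{y\in U}X_y\Big|,
$$
and Hall's theorem gives (iii).

Let $r'$ be the rank function of the partition matroid on $Z$ that allows one element from each block. For $U\subseteq Z$, the choice of $Z$ gives
$$
r'(Z-U)\geq\tfrac14|Z-U|\geq r(Z)-r(U).
$$
By Theorem C, some $\Sigma\subseteq Z$ satisfies (i) and has $r(\Sigma)=r(Z)$. Let $\mathcal K$ be a component of the hypergraph in (ii). The sum of the coordinates in $\mathcal K$ vanishes on each $x_\sigma$ $(\sigma\in\Sigma)$, and hence on each $x_y$ $(y\in Z)$. Thus $X_y\cap\mathcal K$ is empty or equal to $X_y$, which proves (ii). \quad $\Delta$\\

\noindent\textbf{Proof of Theorem 2}. Suppose the contrary. Then each vertex of $S$ has at least $10^{50}-2$ neighbors in $T$. We construct a regular spreading, which by Lemma 2 contradicts the choice of $C$. Put
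$$
m=2100,\quad q=128m,\quad s=32q,\quad D=20qm^3,\quad k=10^{24}.
$$
Then
$$
s\leq D<5\cdot10^{16},\qquad 2Ds+s+m<k,\qquad 90k^2+2D<10^{50}-2. \eqno(3)
$$

\textbf{Step 1. Stars}. A component of $G-C$ is \emph{large} if it has at least $k$ neighbors in $S$, and \emph{small} otherwise. A vertex of $S$ is \emph{wide} if it has at least $2D$ neighbors in large components, and \emph{thin} otherwise. A \emph{border} vertex is a vertex of $S$ with a thin $C$-neighbor.

A \emph{star} consists of a large component, its \emph{center}, and $s$ neighbors of the center in $S$, its \emph{leaves}. We choose stars with disjoint sets of leaves in three rounds. Different stars may have the same center.

In the first round, each large component with at least $2Ds$ thin neighbors gets a star with thin leaves. Hall's theorem allows this, because a thin vertex is adjacent to fewer than $2D$ large components. In the second round, add stars whose leaves are wide border vertices for as long as possible. In the third round, add stars with wide leaves for as long as possible. By maximality and (3),
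\begin{itemize}
\item[\textbf{(a1)}] each large component has fewer than $s$ wide border neighbors that are not leaves of second-round stars;
\item[\textbf{(a2)}] each large component that is not a center has at least $m$ wide neighbors that are leaves.
\end{itemize}

A star is \emph{protected} if at least half of its leaves are border vertices, and \emph{ordinary} otherwise. In each protected star take $16q$ border leaves, in each ordinary star take $16q$ non-border leaves, and split them into sets of size eight. Apply Theorem B to the graph joining the vertices of $S$ at distance one or two. This yields $2q$ \emph{selected} leaves in each star, with any two selected leaves, of the same star or not, at distance at least three.\\

\textbf{Step 2. Narrow vertices}. Let $N$ be the set of thin vertices that are not selected. Then each vertex of $S-N$ is adjacent to a large component. Moreover,
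\begin{itemize}
\item[\textbf{(a3)}] a selected leaf of a protected star has a narrow $C$-neighbor, while both $C$-neighbors of a selected leaf of an ordinary star are wide and not selected.
\end{itemize}

By (3), Lemma 3 gives a forest $F$. A \emph{bundle} is a component of $F$ that has at least three vertices in $S$, all of them narrow. Fix a maximal matching $M$ of $C[N]$. If $N\neq S$, then a large component exists and $|C|\geq k$. So Lemma 4 applies to the sets of narrow vertices of the bundles. We fix the resulting chains and states.\\

\textbf{Step 3. Parts and homes}. Let $Y^0$ be the set of $C$-neighbors of the selected leaves of ordinary stars. For $y\in Y^0$, choose a set $T_y$ of $D$ neighbors of $y$ in large components, so that $T_{a^-}\cap T_{a^+}=\emptyset$ for each such leaf $a$. Call $y\in Y^0$ \emph{sheltered} if it is adjacent to the center of a protected star.

An unsheltered vertex of $Y^0$ is not a leaf of a second-round star. So by (a1), the inequality $s\leq D$ and Hall's theorem, the unsheltered border vertices $y\in Y^0$ can be given distinct vertices $h(y)\in T_y$.

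Let $Y^1$ consist of the unsheltered non-border vertices of $Y^0$. Pair up the selected leaves of each ordinary star, and let the $C$-neighbors in $Y^1$ of each pair form a block. Apply Lemma 5, with $X_y$ the set of large components meeting $T_y$, to obtain $\Sigma\subseteq Z\subseteq Y^1$. For $y\in Y^1-Z$, choose $h(y)\in T_y$ in the component representing $X_y$. Altogether,
\begin{itemize}
\item[\textbf{(a4)}] the map $h$ takes each value at most five times;
\item[\textbf{(a5)}] each ordinary star has $q$ selected leaves with no $C$-neighbor in $\Sigma$.
\end{itemize}

Consider the graph formed by the large components, the set $\Sigma$, and all edges between $\Sigma$ and large components. Its components are called \emph{parts}. For $y\in Z$, the set $T_y$ lies in one part.

A part is \emph{major} if it contains a center, and \emph{minor} otherwise. For each major part fix one star with center in it, protected if possible, and call the part protected or ordinary accordingly. For a leaf $w$ of any star, let $P^*(w)$ be the major part containing the center of that star. By (a2), for each minor part $P$ we can fix a set $W(P)$ of $m$ wide leaves adjacent to a large component in $P$. No $w\in W(P)$ lies in $\Sigma$, since otherwise $P=P^*(w)$.

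Give each $y\in S-(N\cup\Sigma)$ a \emph{home} $P(y)$, which is a part containing a neighbor of $y$ in $T$, as follows. If $y$ is sheltered, take a protected part. If $h(y)$ is defined, take the part containing $h(y)$. If $y\in Z$, take the part containing $T_y$. In the other cases take any such part.\\

\textbf{Step 4. The order}. A \emph{site} is an ordinary part or a chain. The \emph{candidates} of an ordinary part are $q$ selected leaves of its fixed star, as in (a5). The candidates of a chain are the lone vertices in its states, so there are at most two. Let $Y_i$ be the set of $C$-neighbors of the candidates of site $i$, and put $Y=\bigcup_iY_i$. For $y\in Y$, put $O(y)=\{i\mid y\in Y_i\}$, so that $|O(y)|\leq2$. The $C$-neighbors of a lone vertex are border vertices and are not narrow. Together with (a3) and (a5), this gives $Y\cap(N\cup\Sigma)=\emptyset$.

We associate two sets of sites with each part $P$. Put $K(P)=I(P)=\{P\}$ if $P$ is ordinary, and $K(P)=I(P)=\emptyset$ if $P$ is protected. If $P$ is minor, put
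$$
K(P)=\bigcup_{w\in W(P)}K(P^*(w)),
$$
$$
I(P)=K(P)\cup\bigcup_{w\in W(P)\cap Y}\big(O(w)\cup K(P(w))\big).
$$
Thus $K(P)$ consists of at most $m$ ordinary parts, and $|I(P)|\leq2m^2$.\\

\textbf{Claim 1}. The sites can be numbered $1,2,\ldots$ so that
\begin{itemize}
\item[\textbf{(b1)}] if $i$ is a chain and $y\in Y_i$, then each element of $K(P(y))$ is less than $i$;
\item[\textbf{(b2)}] for each $j$, at most $D$ vertices $y\in Y_1\cup\dots\cup Y_j$ satisfy $j\in I(P(y))$.
\end{itemize}

Proof. We number the sites from last to first. Let $\mathcal L$ be the set of sites not yet numbered. The \emph{load} of $j\in\mathcal L$ is the number of $y\in\bigcup_{i\in\mathcal L}Y_i$ with $j\in I(P(y))$. The loads have sum at most $4qm^2|\mathcal L|$, so fewer than $|\mathcal L|/(5m)$ sites have load greater than $D$.

If some chain in $\mathcal L$ has load at most $D$, put it last in $\mathcal L$. Otherwise $\mathcal L$ has fewer than $|\mathcal L|/(5m)$ chains. The sets $K(P(y))$, for $y\in Y_i$ and $i$ a chain in $\mathcal L$, then cover fewer than $4|\mathcal L|/5$ sites. So some ordinary part in $\mathcal L$ has load at most $D$ and lies in none of these sets. Put it last. These choices ensure (b1) and (b2). \quad $\Delta$\\

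From now on we identify the sites with their numbers. For a part $P$ and a vertex $w\in Y$, put
$$
\lambda(P)=\min\{i\mid P(y)=P\mbox{ for some }y\in Y_i\},
$$
$$
\mu(w)=\max\big(O(w)\cup K(P(w))\big),
$$
where $\min\emptyset=\infty$. A minor part $P$ is \emph{critical} if $W(P)\subseteq Y$ and $\mu(w)\geq\lambda(P)$ for all $w\in W(P)$. We claim that
\begin{itemize}
\item[\textbf{(b3)}] each $w\in Y$ belongs to $W(P)$ for at most $D$ critical parts $P$.
\end{itemize}
Indeed, let $j=\mu(w)$. Each such $P$ has $j\in I(P)$ and is the home of a vertex of $Y_1\cup\dots\cup Y_j$. So (b3) follows from (b2).\\

\textbf{Step 5. The roots}. Choose one candidate of each ordinary part and one state of each chain. The lone vertex of a chosen state, if there is one, also counts as a chosen candidate. We call the $C$-neighbors of the chosen candidates flanks. Step 7 shows that this agrees with Definition 2.\\

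\textbf{Claim 2}. The choices can be made so that
\begin{itemize}
\item[\textbf{(c1)}] where defined, $h$ is injective on the flanks of the chosen candidates of ordinary parts;
\item[\textbf{(c2)}] for each critical part $P$, some vertex of $W(P)$ is not a flank;
\item[\textbf{(c3)}] the fixed star of each protected part has a selected leaf that is not a flank.
\end{itemize}

Proof. Make the choices uniformly and independently. For each two $C$-neighbors of candidates of ordinary parts with the same value of $h$, consider the event that both candidates are chosen. The two candidates are different, since $T_{a^-}\cap T_{a^+}=\emptyset$. So this event has probability at most $q^{-2}$. By (a4), each site is involved in at most $8q$ such events.

Next let $W$ be either $W(P)$ for a critical part $P$, or a fixed set of $m$ selected leaves of the fixed star of a protected part. Consider the event that all vertices of $W$ are flanks. It depends on at most $2m$ sites. By (b3) and the disjointness of the leaf sets, each site is involved in at most $2q(D+1)$ such events.

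To bound its probability, recall that $|Y_i|\leq4$ for a chain $i$ and that $|O(y)|\leq2$. So we can greedily find $W_0\subseteq W$ of size $m/7=300$ with at most one vertex in $Y_i$ for each chain $i$. By Lemma 4(ii), each $w\in W_0$ is a flank of a chosen lone vertex with probability at most $3/4$. These 300 events are independent of each other and of the choices at ordinary parts. Further, each vertex is a $C$-neighbor of at most one candidate of an ordinary part. Hence, for $U\subseteq W_0$, the probability that all vertices of $U$ are flanks of chosen candidates of ordinary parts is at most $q^{-|U|/2}$. The event under consideration therefore has probability at most
$$
\sum_{U\subseteq W_0}\Big(\frac34\Big)^{300-|U|}q^{-|U|/2}=\Big(\frac34+q^{-1/2}\Big)^{300}<\Big(\frac45\Big)^{300}<10^{-29}.
$$

Since
$$
2m\Big(\frac8q+2q(D+1)10^{-29}\Big)<\frac18+\frac1{100}<\frac14,
$$
Theorem D applies. \quad $\Delta$\\

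Fix such choices. The root of an ordinary part is its chosen candidate. The root of a protected part is a leaf given by (c3). The root of a bundle is its vertex in the chosen state of its chain. Let $A$ be the set of all these roots. No root lies in $\Sigma$, since the vertices of $\Sigma$ are wide and not selected.\\

\textbf{Step 6. The spreading}. For each minor part $P$, choose $w(P)\in W(P)$ that is not a flank, if there is such a vertex. Otherwise $P$ is not critical by (c2), and we choose $w(P)\in W(P)$ with
$$
\mu(w(P))<\lambda(P). \eqno(4)
$$

Let $\Upsilon$ consist of $F$, a spanning tree of each part, and the following edges, each having one end in $S$ and one in $T$:
\begin{itemize}
\item one edge from each major part to its root;
\item one edge from each minor part $P$ to $w(P)$;
\item one edge from each $v\in S-(N\cup\Sigma\cup A)$ to a part, namely to $P^*(v)$ if $v$ is a leaf of a star and is not a flank, and to $P(v)$ otherwise.
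\end{itemize}
The ends in $T$ of some edges of the last kind will be specified in Step 7. The other ends are arbitrary.

Regard each part as a single node, and direct the listed edges as written. Each part, and each vertex of $S-(N\cup\Sigma\cup A)$, has exactly one outgoing edge. If $P$ is minor and $w=w(P)$ is not a flank, then $w$ is the root of $P^*(w)$ or leads to this root through $P^*(w)$. If $w$ is a flank, then it leads to $P(w)$, and (4) gives
$$
\lambda(P(w))\leq\max O(w)\leq\mu(w)<\lambda(P). \eqno(5)
$$
So every directed walk ends at the root of a major part. Hence the spanning trees and the listed edges form a forest that contains $S-N$ and has one root in each component. By Lemma 3(ii), each component of $F$ either meets this forest in exactly one vertex and has no narrow root, or is a bundle, or is a free path.

For a part $P$, let $\tau(P)=j$ if $P$ lies in the same tree as the ordinary part $j$, and let $\tau(P)=0$ if it lies in the same tree as a protected part. These numbers do not depend on the ends left unspecified. We claim that
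\begin{itemize}
\item[\textbf{(d1)}] if $P$ is major or $w(P)$ is not a flank, then $\tau(P)\in K(P)\cup\{0\}$;
\item[\textbf{(d2)}] if $P$ is minor and $w(P)$ is a flank, then $\tau(P)<\lambda(P)$.
\end{itemize}
The first claim follows from the definition of $K(P)$. For the second, put $w=w(P)$ and $P'=P(w)$, so that $\tau(P)=\tau(P')$. If (d1) applies to $P'$, then $\tau(P')\leq\mu(w)<\lambda(P)$. Otherwise $\tau(P')<\lambda(P')<\lambda(P)$, by (5) and induction on $\lambda$.\\

\textbf{Step 7. Regularity}. A detour in $\Upsilon$ with a narrow end lies in $F$. So (r1) follows from Lemma 3(i).

We turn to (r2). By (a3) and (c3), every chosen candidate is exposed. Every other root has a narrow $C$-neighbor, and is not exposed. Order the exposed roots by the numbers of their sites.

Let $I\subseteq A$ be a segment other than a single exposed root. It consists of roots of protected parts and of narrow roots that are not lone. By Lemma 4(i), it does not contain both ends of an edge of $M$. As $M$ is maximal, $I$ contains neither a whole component of $C[N]$ nor four consecutive narrow vertices. Selected leaves are not consecutive, so $I$ contains at most one root of a protected part. Hence $|I|\leq7$. If $I$ contains a narrow vertex, then the component of $C[N]$ containing that vertex extends to a boundary vertex of $I$. Otherwise $I$ is a single root of a protected part, and (a3) applies. This proves (r2).

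Also $A\neq S$. This follows from $M\neq\emptyset$ if $N=S$, and from (r2) and $|C|\geq k$ otherwise. So $(\Upsilon,A)$ is a spreading.

To prove (r4), let $z$ be a flank and put $P=P(z)$. No flank is a root or lies in a part. So if $P$ is major or $w(P)$ is not a flank, then no ancestor of $z$ is a flank. Otherwise the nearest ancestor of $z$ that is a flank is $w(P)$, and by (5),
$$
\max O(w(P))<\lambda(P)\leq\min O(z).
$$
Repeating this argument gives (r4).

It remains to arrange (r3). By Lemma 3(i), a vertex of a small component has at most one neighbor in $S$ in the forest $\Upsilon$. So we need only consider the vertices of $T$ in a part $P$ with $j=\tau(P)>0$. The flanks adjacent to these vertices in $\Upsilon$ are those with home $P$, and possibly $w(P)$. Let $X$ be the set of vertices with home $P$ that are flanks of a root numbered at most $j$.\\

\textbf{Case 1}. $P$ is minor and $w(P)$ is a flank.\\

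By (d2), $j<\lambda(P)$. So $X=\emptyset$, and (r3) holds in $P$.\\

\textbf{Case 2}. $P$ is major or $w(P)$ is not a flank.\\

By (d1), $j\in K(P)\subseteq I(P)$. Hence $|X|\leq D$ by (b2). By (b1), each $y\in X$ is a flank of the chosen candidate of an ordinary part. It is not sheltered, because $P$ is not protected. So either $h(y)$ is defined or $y\in Z$.

Attach each $y\in X$ of the first type to $h(y)$. These ends are distinct by (c1). Each $y\in X\cap Z$ has the $D$ neighbors $T_y$ in $P$, so we can attach these vertices one at a time to ends not yet used by $X$. Thus (r3) holds in $P$.\\

The spreading is regular, and Lemma 2 gives a cycle through $e$ that is longer than $C$, a contradiction. \quad $\Delta$\\

\noindent\textbf{Proof of Theorem 1}. Apply Theorem 2 to a longest cycle and any one of its edges. \quad $\Delta$

\end{document}
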